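# Minimax estimation of reversible diffusions from low-frequency data in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary reversible diffusion in $\mathbb R^d$ is observed at $N+1$ times with a fixed spacing. We determine the minimax $L^2$ rates for its coefficients on compact interior sets, with no logarithmic loss. For Sobolev smoothness $s$, the rate is $N^{-s/(2s+2+d)}$ for an isotropic diffusion coefficient and $N^{-s/(2s+4+d)}$ for a general diffusion matrix in dimension $d\ge2$. The rate for the drift is $N^{-(s-1)/(2s+2+d)}$ in both cases. The invariant density is unknown, the state space may be unbounded, and smoothness is needed only near the set where the loss is measured. For reflected diffusions on $[0,1]$ we also find the exact rates on the whole interval, which are slower than the interior rates of Gobet, Hoffmann and Reiß.

## 1. Results

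We observe $X_0,X_\Delta,\dots,X_{N\Delta}$ from a stationary diffusion $dX_t=b(X_t)dt+\sigma(X_t)dW_t$. The spacing $\Delta>0$ is fixed and $N\to\infty$.

### 1.1 Previous work

**Dimension one.** Gobet, Hoffmann and Reiß [9] treat reflected diffusions on $[0,1]$ with $\sigma\in H^s$, $b\in H^{s-1}$ and $s>1$. On compact subintervals of $(0,1)$ they obtain the minimax rates $N^{-s/(2s+3)}$ for $\sigma^2$ and $N^{-(s-1)/(2s+3)}$ for $b$. They leave open the real line and the rate on all of $[0,1]$. Later work covers random sampling and adaptation [6], varying frequencies [5] and posterior contraction [12], again with interior loss. Söhl and Trabs [13] treat the real line with constant volatility.

**Higher dimensions.** Nickl [11] studies the generator $\operatorname{div}(f\nabla)$ on a smooth bounded convex domain. There $f$ is scalar and known near the boundary, and the invariant law is uniform. He obtains logarithmic rates for $f$ in general, and algebraic rates under a condition related to the hot spots conjecture. Algorithms for this model are given in [8].

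Alberti, Barnes, Jambhale and Nickl [1] remove the hot spots condition. They obtain the rate $N^{-(s-1)/(2s+2+d)}$ for $f$ in $L^1$, for $s>\max(2+d/2,\,2d-1)$. To my knowledge this is the best previous result for $d\ge2$. The minimax theorems in [1, 11] concern the transition operator, not the coefficients.

### 1.2 The model

Let $E\subseteq\mathbb R^d$ be open and connected. A parameter $\theta=(\mu,A)$ consists of a probability density $\mu$ on $E$ and a measurable field $A$ of symmetric positive definite matrices. We assume that $\mu^{\pm1}$ and $A^{\pm1}$ are locally bounded. Put
$$S=\mu A,\qquad \mathcal E(f)=\int_E\nabla f\cdot S\nabla f\,dx ,$$
with form domain $\{f\in L^2(\mu)\cap H^1_{\rm loc}:\mathcal E(f)<\infty\}$. The associated self-adjoint generator on $L^2(\mu)$ is
$$Lf=\mu^{-1}\operatorname{div}(S\nabla f).$$
Where the coefficients are differentiable, $Lf=A:\nabla^2f+b\cdot\nabla f$ with $b=\mu^{-1}\operatorname{div}S$. This is the reversible diffusion with $\sigma\sigma^\top=2A$, conormally reflected at $\partial E$. The data form the stationary Markov chain with transition operator $P=e^{\Delta L}$.

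Fix constants $s,M,\beta>0$, a bounded open set $U\subseteq E$ and a compact set $K\subset U$ with nonempty interior. For each $J\ge1$ fix a partition $\mathcal C_J$ of $E$ into at most $J$ Borel sets. Let $\Theta_s$ be the set of parameters satisfying the following two conditions.

**(L) Local smoothness.** $\|\mu\|_{H^s(U)}\le M$ and $\|A\|_{H^s(U)}\le M$. On $U$ we have $\mu\ge1/M$ and $A\ge I/M$.

**(G) Global mixing.** For all $f$ in the form domain and all $J$,
$$\operatorname{Ent}_\mu(f^2)\le M\,\mathcal E(f),\qquad \|f-\mathbb E_\mu[f\mid\mathcal C_J]\|_{L^2(\mu)}^2\le MJ^{-\beta}\,\mathcal E(f).$$

Here $H^s(U)$ is the space of restrictions of $H^s(\mathbb R^d)$. Let $\Theta_s^{\rm iso}$ be the subclass in which each $A(x)$ is a multiple of the identity.

Condition (G) needs no smoothness. Section 7 verifies it, with common partitions and constants, in each of the following families.

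1. $E$ is a bounded Lipschitz domain, $C^{-1}\le\mu\le C$ and $A\ge I/C$.
2. $E=\mathbb R^d$, $A\ge I/C$ and $C^{-1}\le\mu e^{V}\le C$, for some unknown $V\in C^2$ with $\nabla^2V\ge I/C$ and $|\nabla V(x)|\le C(1+|x|)^\alpha$, where $\alpha\ge1$ is fixed. This includes Ornstein–Uhlenbeck and double-well models.

### 1.3 The theorems

Write
$$\mathcal R_N(A;\Theta)=\inf_{\hat A}\sup_{\theta\in\Theta}\big(\mathbb E_\theta\|\hat A-A\|^2_{L^2(K)}\big)^{1/2},$$
and define $\mathcal R_N(b;\Theta)$ in the same way.

**Theorem 1 (upper bounds).**

(a) If $s>\max(1,d/2)$, then
$$\mathcal R_N(A;\Theta_s^{\rm iso})\lesssim N^{-\frac{s}{2s+2+d}},\qquad \mathcal R_N(b;\Theta_s^{\rm iso})\lesssim N^{-\frac{s-1}{2s+2+d}}.$$

(b) If $d\ge2$ and $s>1+d/2$, then
$$\mathcal R_N(A;\Theta_s)\lesssim N^{-\frac{s}{2s+4+d}},\qquad \mathcal R_N(b;\Theta_s)\lesssim N^{-\frac{s-1}{2s+2+d}}.$$

Call an isotropic parameter $\theta_0=(\mu_0,A_0)$ a *base point* if:

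- it satisfies (L) and (G) with a constant $M_0<M$;
- it is $C^\infty$ on some open cube $Q_0\subset K$;
- its transition density with respect to $\mu_0$ is bounded below by a positive constant.

Both families above contain a base point when $C$ and $M$ are large enough (Section 7).

**Theorem 2 (lower bounds).** If a base point exists, all four bounds in Theorem 1 are sharp up to constants. The lower bounds hold even if it is known that $\mu=\mu_0$ and that $A=A_0$ outside $Q_0$. The lower bound $N^{-s/(2s+4+d)}$ holds even if the drift is known as well.

**Theorem 3 (the whole interval).** Let $s>1$. Consider the class of [9]: reflected diffusions on $[0,1]$ with $\|\sigma\|_{H^s}\le C_0$, $\|b\|_{H^{s-1}}\le C_0$ and $\sigma\ge c_0>0$. Suppose some constant $\sigma$, with $b=0$, satisfies these inequalities strictly. Then the minimax root mean squared risks in $L^2([0,1])$ are of exact order
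$$N^{-\frac{s}{2s+4}}\ \text{ for }\sigma^2,\qquad N^{-\frac{s-1}{2s+4}}\ \text{ for }b.$$

Theorem 1(a) with $E=U=(0,1)$ recovers the rates of [9] in their full range $s>1$. With $E=\mathbb R$ it extends them to the real line, with loss on compact sets.

In the model of [1, 11], the coefficient is known outside a compact set. Theorems 1(a) and 2 then give the exact rate $N^{-s/(2s+2+d)}$ in $L^2(E)$. Compared with [1], the rate is faster, the norm is stronger and the smoothness requirement is weaker.

Reversibility cannot simply be dropped. In the plane, the drifts $-x$ and $-x+2\pi\Delta^{-1}(-x_2,x_1)$, with $\sigma=I$, give the same law to the observations. Our estimators use $s$ and the constants of the class. We do not address adaptation, or loss up to the boundary when $d\ge2$.

### 1.4 Method and credit

We replace the eigenfunction used in [9] by functions $u=g(P)\phi$, where $g$ is a fixed polynomial. Such a $u$ is a regression function of the data. It satisfies
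$$\operatorname{div}(S\nabla u)=w,\qquad w:=\mu Lu,$$
which is a linear equation for $S$. The function $w$ involves $\log P$. We estimate it from correlations at finitely many lags, without any global smoothness (Proposition 8). We then solve for $S$ in a weak norm. For a general matrix this norm uses two different scales.

Approximating a coordinate function by low spectral modes is an idea of [1]. The use of solutions close to linear and quadratic polynomials comes from deterministic inverse problems with internal data [3]. An extra loss of derivatives for anisotropic coefficients is also known in that setting [4]. Proposition 8 uses a duality argument of Aubin–Nitsche type, and Proposition 9 a multiscale fit in the style of Nemirovski. Bounding the information by a Hilbert–Schmidt norm follows [9, 11]. In particular, the isotropic information bound in Section 5 is a version of [11, Theorem 11].

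## 2. Preliminaries

We take $\Delta=1$; replacing $L$ by $\Delta L$ changes only constants. Throughout, $s>\max(1,d/2)$ and $N$ is large. Constants are uniform in $N$ and over the class.

For a random variable $Z\ge0$, the notation $Z\preceq a$ means $\mathbb EZ^2\lesssim a^2$. All minimisations below are of continuous criteria over compact sets (closed Sobolev balls are compact in weaker Sobolev norms), so minimisers can be chosen measurably.

We write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$, and $|f|_t=\|(I-L)^{t/2}f\|_\mu$. Once a cube $Q$ is fixed, $\|\cdot\|$ is the norm of $L^2(Q,dx)$, and $H^{-1}(Q)$ is the dual of $H^1_0(Q)$.

We use the following standard facts. Since $s>d/2$, functions in $H^s$ are Hölder continuous and are bounded multipliers of $H^t$ for $0\le t\le s$. Smooth functions of them, such as $1/\mu$, are again locally in $H^s$. For $0\le j\le t$ and $0<\rho\le1$,
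$$\|f\|_{H^j(Q)}\lesssim\rho^{-j}\|f\|+\rho^{t-j}\|f\|_{H^t(Q)}.\tag{1}$$

For $1/\rho\in\mathbb N$, split $Q$ into $\rho^{-d}$ congruent cubes, called *cells*. Let $\mathcal P_\rho^-$ and $\mathcal P_\rho$ be the spaces of cellwise polynomials of degree at most $\lceil s\rceil$ and $\lceil s\rceil+4$, respectively, in each variable. Let $\pi_\rho^-$ and $\pi_\rho$ be the orthogonal projections onto them in $L^2(Q)$. By the Bramble–Hilbert lemma,
$$\|f-\pi_\rho f\|\le\|f-\pi^-_\rho f\|\lesssim\rho^t\|f\|_{H^t(Q)},\qquad 0\le t\le s+1.\tag{2}$$

We use two scales $h\le\delta$, defined by
$$1/h=\lceil N^{1/(2s+2+d)}\rceil,\qquad 1/\delta=\lceil N^{1/(2s+4+d)}\rceil .$$
They satisfy
$$(Nh^d)^{-1/2}\asymp h^{s+1},\qquad (N\delta^d)^{-1/2}\asymp\delta^{s+2}.\tag{3}$$

**Lemma 4 (interior regularity).** Let $O\Subset O'\Subset U$ be open sets and $1\le r\le s$. If $f\in H^1(O')$ and $\operatorname{div}(S\nabla f)=F$ on $O'$, then
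$$\|f\|_{H^{r+1}(O)}\lesssim\|F\|_{H^{r-1}(O')}+\|f\|_{H^1(O')}.$$

*Proof.* Fix $x_0\in\overline O$ and put $S_\rho(y)=S(x_0+\rho y)$. On $\{|y|<2\}$, the function $S_\rho-S(x_0)$ tends to zero uniformly as $\rho\to0$, by Hölder continuity. Its top-order $H^s$ seminorm is $O(\rho^{s-d/2})$. So its $H^s$ norm tends to zero, uniformly over the class and over $x_0$.

Multiply it by a cutoff equal to one on the unit ball, and call the result $\Sigma$. For a fixed small $\rho$, a Neumann series shows that
$$\mathcal A=I-\operatorname{div}\big((S(x_0)+\Sigma)\nabla\big)$$
is an isomorphism $H^{t+1}(\mathbb R^d)\to H^{t-1}(\mathbb R^d)$ for all $t\in[0,s]$, with uniform bounds.

Work in the rescaled variables, and let $\eta$ be a cutoff supported in the unit ball. Then
$$\mathcal A(\eta f)=\eta f-\eta F-\nabla\eta\cdot S_\rho\nabla f-\operatorname{div}(fS_\rho\nabla\eta).$$
If $f$ is locally in $H^t$ with $1\le t\le r$, the right side is in $H^{t-1}$. By uniqueness in $H^1$, we get $\eta f\in H^{t+1}$, with the corresponding bound. Apply this for $t=1,\dots,\lfloor r\rfloor,r$ with shrinking cutoffs, and cover $\overline O$ by finitely many balls. ∎

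**Lemma 5.** For $\chi\in C_c^\infty(U)$ and $0\le t\le s+1$,
$$\|\chi f\|_{H^t(\mathbb R^d)}\lesssim|f|_t,\qquad |\chi f|_t\lesssim\|f\|_{H^t(\mathbb R^d)}.$$

*Proof.* The case $t=0$ is clear. Suppose both statements hold at $t-2$ for all cutoffs, where $2\le t\le s+1$.

The first statement at $t$ follows from Lemma 4 with $r=t-1$ and $F=\mu Lf$. For the second, integration by parts shows that $\chi f\in D(L)$. The function $L(\chi f)=\mu^{-1}\operatorname{div}(S\nabla(\chi f))$ is supported in $\operatorname{supp}\chi$ and has $H^{t-2}$ norm $\lesssim\|f\|_{H^t}$. Hence $|\chi f|_t=|(I-L)(\chi f)|_{t-2}\lesssim\|f\|_{H^t}$.

This gives $t=2$. Interpolation gives $t\in[0,2]$, and induction gives the rest. ∎

All our statistics involve at most a fixed number $R$ of lags. For $Z=Z(X_0,\dots,X_R)$, let $\mathbb P_NZ$ be the average of $Z(X_i,\dots,X_{i+R})$ over $0\le i\le N-R$.

**Lemma 6.** If $Z$ takes values in a separable Hilbert space, then
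$$|\mathbb P_NZ-\mathbb EZ|\preceq N^{-1/2}(\mathbb E|Z|^2)^{1/2}.$$

*Proof.* By summing over coordinates we may assume that $Z$ is real and centred. Condition (G) with $J=1$ shows that $P$ has norm at most $e^{-1/M}$ on centred functions. At a lag $l\ge R$ the covariance is $\langle z_R,P^{l-R}z_0\rangle_\mu$, where $z_i(x)=\mathbb E[Z\mid X_i=x]$. Its absolute value is at most $e^{-(l-R)/M}\mathbb EZ^2$. At smaller lags use Cauchy–Schwarz, and sum over the lags. ∎

For a fixed polynomial $q(x)=\sum q_kx^k$, the *empirical version* of $\langle f_1,q(P)f_2\rangle_\mu$ is $\mathbb P_N[f_1(X_0)\sum_kq_kf_2(X_k)]$. By Lemma 6 its error is
$$\preceq\|f_1\|_\mu\|f_2\|_\infty N^{-1/2}.\tag{4}$$

## 3. Estimating $u$ and $\mu Lu$

Put
$$J=\lceil h^{-1/3}\rceil,\qquad p=1+e^{4/M},\qquad \gamma=\min(\beta/2,\ 1/2-1/p)>0.$$
Fix an integer $m\ge3(2s+2+d)/\gamma$. It does not depend on $N$, and $J^{-\gamma m}\lesssim1/N$.

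Let $C_j$ be the sets of the partition $\mathcal C_J$. For a coefficient vector $c=(c_{kj})$, with Euclidean norm $|c|$, define
$$Tc=\sum_{k=0}^{m-1}\sum_jc_{kj}P^k1_{C_j}\in L^2(\mu).$$
Then $\|Tc\|_\mu\le\sqrt m\,|c|$. The range of $T$ has small dimension, but it approximates the range of $P^m$ very accurately.

**Lemma 7.** For each $f\in L^2(\mu)$ there is a vector $c$ with
$$|c|\le\sqrt m\,J\|f\|_\mu,\qquad \|P^mf-Tc\|_\mu\lesssim N^{-1}\|f\|_\mu.$$

*Proof.* Let $\Pi$ be the orthogonal projection in $L^2(\mu)$ onto the span of those $1_{C_j}$ with $\mu(C_j)\ge J^{-2}$. The coefficient vector of $\Pi f$ has norm at most $J\|f\|_\mu$. The union $E'$ of the other sets has measure at most $1/J$.

By Gross's theorem [2, Theorem 5.2.3], the first inequality in (G) gives $\|Pf\|_{L^p(\mu)}\le\|f\|_\mu$. Also $\mathcal E(Pf)\le\|f\|_\mu^2$ by the spectral theorem. Use the second inequality in (G) off $E'$ and Hölder's inequality on $E'$. This shows that $P_\perp=(I-\Pi)P$ has norm
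$$\|P_\perp\|\le\sqrt M J^{-\beta/2}+J^{-(1/2-1/p)}\lesssim J^{-\gamma}.$$
We also have $\|P_\perp\|\le1$. The lemma now follows from the telescoping identity
$$P^m=\sum_{k=0}^{m-1}P^k\,\Pi P\,P_\perp^{m-1-k}+P_\perp^m.\qquad∎$$

For the rest of this section, fix a cube $Q\subseteq U$, a bounded function $\phi$, and a polynomial $g(x)=x^{2m+2}q(x)$ with $q$ a polynomial. None of these depends on $N$ or $\theta$. Put $u=g(P)\phi$ and $w=\mu Lu$, and assume that
$$\|u\|_{H^{s+1}(Q)}+\|w\|_{H^s(Q)}\lesssim1.\tag{5}$$

**Proposition 8.** There is an estimator $\hat w$ with $\|\hat w-w\|\preceq h^s$.

*Proof.* For $0\le t\le1$ let $B_t=(1-t)I+tP$. Since $0\le P\le I$, for $t<1$ the operator $B_t$ is invertible and $\|B_t^{-1}P\|\le1$. Put
$$F=(P-I)P^{m+1}q(P)\phi,\qquad y_t=B_t^{-1}F.$$
The identity $\log x=\int_0^1\frac{x-1}{1-t+tx}\,dt$ and the spectral theorem give
$$Lu=P^{m+1}\int_0^1y_t\,dt.\tag{6}$$
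The vector $y_t$ is $P^m$ applied to $B_t^{-1}P(P-I)q(P)\phi$, whose norm is bounded uniformly in $t$. By Lemma 7 there are vectors $c_t$ with $|c_t|\le C_1J$ and $\|Tc_t-y_t\|_\mu\lesssim1/N$. The constant $C_1$ is known.

*Step 1: empirical Galerkin equations.* Let $G_t=T^*B_tT=(1-t)G_0+tG_1$ and $r=T^*F$. Then
$$|G_tc_t-r|=|T^*B_t(Tc_t-y_t)|\lesssim1/N.$$
Because $P$ is self-adjoint, every entry of $G_0$, $G_1$ and $r$ has an empirical version. Denote these by hats, and put $\hat G_t=(1-t)\hat G_0+t\hat G_1$. There are $O(J^2)$ entries, so (4) gives
$$\xi:=\|\hat G_0-G_0\|_{\rm op}+\|\hat G_1-G_1\|_{\rm op}+|\hat r-r|+N^{-1}\preceq JN^{-1/2}.$$
Let $\hat c_t$ minimise $|\hat G_tc-\hat r|$ over $|c|\le C_1J$. Comparison with $c_t$ gives $|G_t\hat c_t-r|\lesssim J\xi$ for every $t<1$.

*Step 2: duality.* Let $\|\zeta\|_\mu\le1$. Lemma 7, applied to $B_t^{-1}P\zeta$, gives a vector $c'$ with $|c'|\lesssim J$ and $\|B_t^{-1}P^{m+1}\zeta-Tc'\|_\mu\lesssim1/N$. Therefore
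$$\begin{aligned}\langle\zeta,P^{m+1}(T\hat c_t-y_t)\rangle_\mu&=\langle B_t^{-1}P^{m+1}\zeta,\ B_tT\hat c_t-F\rangle_\mu\\&=c'\cdot(G_t\hat c_t-r)+O(J/N)=O(J^2\xi).\end{aligned}$$
Put $\hat c=\int_0^1\hat c_t\,dt$. By (6),
$$\|P^{m+1}T\hat c-Lu\|_\mu\preceq J^3N^{-1/2}.\tag{7}$$

*Step 3: projection.* Let $(\psi_\nu)$ be an orthonormal basis of $\mathcal P_h$, extended by zero outside $Q$. Let $\Lambda$ be the matrix with entries $\Lambda_{\nu,kj}=\langle\psi_\nu,P^{m+1+k}1_{C_j}\rangle_\mu$, and let $\hat\Lambda$ be its empirical version. Define
$$\hat w=\sum_\nu(\hat\Lambda\hat c)_\nu\psi_\nu.$$
With $\Lambda$ in place of $\hat\Lambda$, this sum equals $\pi_h(\mu P^{m+1}T\hat c)$. The matrix has $O(Jh^{-d})$ entries, and $|\hat c|\le C_1J$. So (2), (4), (5) and (7) give
$$\|\hat w-w\|\preceq J^{3/2}(Nh^d)^{-1/2}+J^3N^{-1/2}+h^s.$$
The right side is $O(h^s)$, by (3) and $J^3\lesssim1/h$. ∎

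We turn to $u$. Write $g(x)=\sum g_kx^k$ and $Y=\sum g_k\phi(X_k)$. Then $Y$ is bounded and $\mathbb E[Y\mid X_0]=u(X_0)$. Take an orthonormal basis $(\psi_\nu)$ of $\mathcal P_\rho$ in which each function is supported in one cell. Define the projected residual
$$D_\rho f=\sum_\nu\psi_\nu\,\mathbb P_N\big[\psi_\nu(X_0)(Y-f(X_0))\big].$$
Let $\mathcal U$ be a fixed bounded subset of $H^{s+1}(Q)$. For every deterministic weight $\omega$ that is constant on cells,
$$\sup_{f\in\mathcal U}\big\|\omega\,[D_\rho f-\pi_\rho(\mu(u-f))]\big\|\preceq N^{-1/2}\Big(\sum_{\rm cells}\omega^2\Big)^{1/2}.\tag{8}$$
To see this, use the Sobolev embedding to write $f(x)=\langle f,k_x\rangle_{H^{s+1}}$ with $\sup_x\|k_x\|_{H^{s+1}}<\infty$. Then apply Lemma 6 to the Hilbert-valued variables $((\omega\psi_\nu)(X_0)Y)_\nu$ and $((\omega\psi_\nu)(X_0)k_{X_0})_\nu$.

**Proposition 9.** There is an estimator $\hat u\in H^{s+1}(Q)$ whose error $e=\hat u-u$ satisfies
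$$\|e\|_{H^j(Q)}\preceq h^{s+1-j}\quad(j=0,1,2),\qquad \|\pi_\delta(\mu e)\|\preceq\delta^{s+2}.$$

*Proof.* Let $\mathcal U$ be a closed ball of $H^{s+1}(Q)$ containing $u$ for every $\theta$. Let $\hat u$ minimise
$$h^{d/2}\|D_hf\|+\delta^{d/2}\|D_\delta f\|$$
over $f\in\mathcal U$. Comparison with $f=u$, together with (8), gives
$$h^{d/2}\|\pi_h(\mu e)\|+\delta^{d/2}\|\pi_\delta(\mu e)\|\preceq N^{-1/2}.$$
By (3), this proves the last claim and also $\|\pi_h(\mu e)\|\preceq h^{s+1}$. Since $\|e\|_{H^{s+1}}\lesssim1$, (2) gives
$$\|e\|^2\lesssim\int_Q\mu e^2=\int_Qe\,\pi_h(\mu e)+\int_Q\mu e\,(e-\pi_he)\lesssim\|e\|\big(\|\pi_h(\mu e)\|+h^{s+1}\big).$$
This is the case $j=0$. The cases $j=1,2$ follow from (1). ∎

## 4. Proof of Theorem 1

The set $K$ is covered by finitely many open cubes $Q\Subset U$. It suffices to estimate on one of them.

### 4.1 A weak norm

On each cell of scale $\delta$, use coordinates $y\in[0,1]^d$ and put $\vartheta=\prod_iy_i^2(1-y_i)^2$. Let $\mathcal W_\delta=\{\vartheta p:p\in\mathcal P_\delta^-\}$.

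Each $\psi\in\mathcal W_\delta$ vanishes, together with its gradient, on all cell boundaries. Thus $\psi\in H_0^2(Q)$ and its second derivatives lie in $\mathcal P_\delta$. By scaling, $\|\psi\|_{H^j}\lesssim\delta^{-j}\|\psi\|$ for $j=1,2$. Define
$$\|f\|_\delta=\|f\|_{H^{-1}(Q)}+\sup\Big\{\int_Qf\psi:\ \psi\in\mathcal W_\delta,\ \|\psi\|\le1\Big\}.$$
Clearly $\|f\|_\delta\lesssim\|f\|$.

**Lemma 10.** Uniformly in $\delta$,
$$\|af\|_\delta\lesssim\|a\|_{C^1(\overline Q)}\|f\|_\delta,\tag{9}$$
$$\|f\|\lesssim\|f\|_\delta+\delta^s\|f\|_{H^s(Q)}.\tag{10}$$

*Proof.* Multiplication by $a$ has norm $\lesssim\|a\|_{C^1}$ on $H^{-1}(Q)$. Let $\bar a$ be the cellwise mean of $a$. For $\psi\in\mathcal W_\delta$, write $a\psi=\bar a\psi+(a-\bar a)\psi$. The first term is in $\mathcal W_\delta$. The second is in $H_0^1(Q)$, with norm
$$\lesssim\|a\|_{C^1}(\|\psi\|+\delta\|\nabla\psi\|)\lesssim\|a\|_{C^1}\|\psi\|.$$
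This proves (9).

For (10), let $p=\pi_\delta^-f$. Equivalence of norms on polynomials gives
$$\|p\|^2\lesssim\int_Q\vartheta p^2=\int_Qf\,\vartheta p+\int_Q(p-f)\,\vartheta p\le(\|f\|_\delta+\|f-p\|)\|p\|.$$
Now use (2). ∎

### 4.2 Stability

Let $\Phi\subset C_c^\infty(U)$ be a finite family whose restrictions to $Q$ are the monomials $x_i$ and $x_ix_j$.

**Lemma 11.** There is $\varepsilon_0>0$, depending only on $Q$ and $s$, with the following property. Let $H\in H^s(Q)$ be a symmetric matrix field, and let $(u_\phi)_{\phi\in\Phi}$ be functions on $Q$.

(a) If $H$ is isotropic and $\|u_\phi-\phi\|_{C^1(\overline Q)}\le\varepsilon_0$ for all $\phi$, then
$$\|H\|\lesssim\sum_\phi\|\operatorname{div}(H\nabla u_\phi)\|_{H^{-1}(Q)}.$$

(b) If $\|u_\phi-\phi\|_{C^2(\overline Q)}\le\varepsilon_0$ for all $\phi$, then
$$\|\operatorname{div}H\|\lesssim\sum_\phi\|\operatorname{div}(H\nabla u_\phi)\|,$$
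$$\|H\|\lesssim\sum_\phi\|\operatorname{div}(H\nabla u_\phi)\|_\delta+\delta^s\|H\|_{H^s(Q)}.$$

*Proof.* We have
$$\operatorname{div}(H\nabla x_i)=(\operatorname{div}H)_i,$$
$$\operatorname{div}(H\nabla(x_ix_j))=x_i(\operatorname{div}H)_j+x_j(\operatorname{div}H)_i+2H_{ij}.$$
Let $\|\cdot\|_X$ be any of $\|\cdot\|_{H^{-1}}$, $\|\cdot\|$ and $\|\cdot\|_\delta$. The coordinates are bounded multipliers for each of these norms, so
$$\|H\|_X+\|\operatorname{div}H\|_X\lesssim\sum_\phi\|\operatorname{div}(H\nabla\phi)\|_X.\tag{11}$$
Put $r=u_\phi-\phi$.

(a) Nečas's inequality [10] states that $\|f\|\lesssim\|f\|_{H^{-1}}+\|\nabla f\|_{H^{-1}}$ on a bounded Lipschitz domain. If $H=fI$, then $\operatorname{div}H=\nabla f$. So (11) gives the claim with $\phi$ in place of $u_\phi$. The error satisfies $\|\operatorname{div}(H\nabla r)\|_{H^{-1}}\lesssim\varepsilon_0\|H\|$ and can be absorbed into the left side.

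(b) We have $\operatorname{div}(H\nabla r)=\operatorname{div}H\cdot\nabla r+H:\nabla^2r$. Its $L^2$ norm is $\lesssim\varepsilon_0(\|H\|+\|\operatorname{div}H\|)$. Absorbing this in (11) gives the first claim.

By (10) and (11),
$$\|H\|+\|\operatorname{div}H\|_\delta\lesssim\sum_\phi\|\operatorname{div}(H\nabla\phi)\|_\delta+\delta^s\|H\|_{H^s}.$$
By (9), $\|\operatorname{div}(H\nabla r)\|_\delta\lesssim\varepsilon_0(\|H\|+\|\operatorname{div}H\|_\delta)$. Absorbing this gives the second claim. ∎

### 4.3 Choice of the polynomial

Let
$$g(x)=\big(1-(1-x)^n\big)^{2m+2},\qquad u_\phi=g(P)\phi,\qquad w_\phi=\mu Lu_\phi.$$
The polynomial $g$ is divisible by $x^{2m+2}$ and maps $[0,1]$ into $[0,1]$. As $n\to\infty$, it tends to one locally uniformly on $(0,1]$. For $0\le t<s+1$, Lemma 5 gives
$$\|u_\phi-\phi\|_{H^t(Q)}\lesssim|u_\phi-\phi|_t\le|\phi|_{s+1}\,\sup_{\lambda\ge0}\,(1+\lambda)^{(t-s-1)/2}\big(1-g(e^{-\lambda})\big).$$
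Lemma 5 also bounds $|\phi|_{s+1}$. So the right side tends to zero as $n\to\infty$, uniformly over the class.

In case (a) of the theorem take $t>1+d/2$, and in case (b) take $t>2+d/2$. By the Sobolev embedding, one fixed $n$ makes the hypothesis of the corresponding part of Lemma 11 hold for every $\theta$.

With this $n$ we have $g(x)\lesssim x$ on $[0,1]$. Hence $|u_\phi|_{s+2}\lesssim1$, and Lemma 5 gives (5). Let $\hat w_\phi$ and $\hat u_\phi=u_\phi+e_\phi$ be the estimators of Propositions 8 and 9.

### 4.4 Estimating $S$

Let $\mathcal S$ be a closed ball of symmetric matrix fields in $H^s(Q)$ that contains $S$ for every $\theta$. In case (a), restrict it to isotropic fields. Put
$$\|f\|_*=\begin{cases}h^{-s}\|f\|_{H^{-1}(Q)}&\text{in case (a)},\\ \delta^{-s}\|f\|_\delta+h^{1-s}\|f\|&\text{in case (b)}.\end{cases}$$
Let $\hat S$ solve the convex problem
$$\min_{\Sigma\in\mathcal S}\ \sum_\phi\|\operatorname{div}(\Sigma\nabla\hat u_\phi)-\hat w_\phi\|_*,$$
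and put $H=\hat S-S$. Since $\operatorname{div}(S\nabla u_\phi)=w_\phi$, comparison with $\Sigma=S$ gives
$$\sum_\phi\|\operatorname{div}(H\nabla u_\phi)\|_*\le2\sum_\phi\Big(\sup_{\Sigma\in\mathcal S}\|\operatorname{div}(\Sigma\nabla e_\phi)\|_*+\|\hat w_\phi-w_\phi\|_*\Big).\tag{12}$$
We show that the right side is $\preceq1$. For the terms with $\hat w_\phi$ this follows from Proposition 8. Write $e=e_\phi$.

*Case (a).* Uniformly in $\Sigma\in\mathcal S$, we have $\|\operatorname{div}(\Sigma\nabla e)\|_{H^{-1}}\lesssim\|e\|_{H^1}\preceq h^s$. Now (12), Lemma 11(a) and (1) give
$$\|H\|\preceq h^s,\qquad\|\operatorname{div}H\|\preceq h^{s-1}.\tag{13}$$

*Case (b).* Here $\mu$ and the elements of $\mathcal S$ are bounded in $C^1(\overline Q)$. Thus $\|\operatorname{div}(\Sigma\nabla e)\|\lesssim\|e\|_{H^2}\preceq h^{s-1}$. By (9),
$$\|\operatorname{div}(\Sigma\nabla e)\|_\delta\lesssim\|e\|_{H^1}+\sum_{i,j}\|\partial_{ij}e\|_\delta.$$
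Let $\bar\mu$ be the cellwise mean of $\mu$ at scale $\delta$. Take $\psi\in\mathcal W_\delta$ with $\|\psi\|\le1$. Then $\bar\mu^{-1}\partial_{ij}\psi\in\mathcal P_\delta$, so
$$\begin{aligned}\int_Q\psi\,\partial_{ij}e&=\int_Q\mu e\,\bar\mu^{-1}\partial_{ij}\psi+\int_Qe\,(1-\mu/\bar\mu)\,\partial_{ij}\psi\\&\lesssim\delta^{-2}\|\pi_\delta(\mu e)\|+\delta^{-1}\|e\|.\end{aligned}$$
Also $\|\partial_{ij}e\|_{H^{-1}}\lesssim\|e\|_{H^1}$. Proposition 9 and $h\le\delta$ now give
$$\sup_{\Sigma\in\mathcal S}\|\operatorname{div}(\Sigma\nabla e)\|_\delta\preceq h^s+\delta^s+\delta^{-1}h^{s+1}\lesssim\delta^s.$$
By (12) and Lemma 11(b),
$$\|H\|\preceq\delta^s,\qquad\|\operatorname{div}H\|\preceq h^{s-1}.\tag{14}$$

### 4.5 From $S$ to $A$ and $b$

This step is valid on any cube $Q\subseteq U$. By (2), (3) and Lemma 6, the density estimator $\sum_\nu\psi_\nu\,\mathbb P_N\psi_\nu(X_0)\in\mathcal P_h$ has $L^2$ error $\preceq h^s$. Let $\hat\mu$ be its $L^2$ projection onto the closed convex set $\{f\ge1/M,\ \|f\|_{H^s(Q)}\le M\}$. Then $\|\hat\mu-\mu\|\preceq h^s$, and (1) gives $\|\hat\mu-\mu\|_{H^1}\preceq h^{s-1}$.

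Put $\hat A=\hat S/\hat\mu$ and $\hat b=\operatorname{div}\hat S/\hat\mu$. Then
$$\hat A-A=\frac{H+A(\mu-\hat\mu)}{\hat\mu},\qquad \hat b-b=\frac{\operatorname{div}H+b(\mu-\hat\mu)}{\hat\mu}.$$
The field $A$ is bounded on $Q$. Since $S$ is a multiplier of $H^1$ and $\mu bf=\operatorname{div}(fS)-S\nabla f$, we have $\|bf\|\lesssim\|f\|_{H^1}$. Hence
$$\|\hat A-A\|\lesssim\|H\|+\|\hat\mu-\mu\|,\qquad\|\hat b-b\|\lesssim\|\operatorname{div}H\|+\|\hat\mu-\mu\|_{H^1}.\tag{15}$$
Together with (13) and (14), this proves Theorem 1. ∎

## 5. Proof of Theorem 2

**Lemma 12.** Let $\theta_0,\theta_1$ satisfy (G) and have the same $\mu$ and the same form domain. Suppose the transition density $p_0$ of $\theta_0$ with respect to $\mu$ is at least $c>0$. Put $H=S_1-S_0$, and let $|\cdot|_{t,i}$ be the norm $|\cdot|_t$ of $\theta_i$. Suppose that for some fixed $k$ and for $i=0,1$,
$$\Big|\int\nabla z\cdot H\nabla f\Big|\le\Gamma\,|z|_{2,i}\,|f|_{k,1-i}.\tag{16}$$
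Then the Kullback–Leibler divergence between the laws of the data satisfies $\mathrm{KL}(\theta_1,\theta_0)\lesssim N\Gamma^2$.

*Proof.* By (G), $\mathcal E(f)\ge M^{-1}J^\beta\|f\|_\mu^2$ on a subspace of codimension at most $J$. By the min–max principle, $-L_0$ and $-L_1$ have orthonormal eigenbases $(e_j^0)_{j\ge0}$ and $(e_j^1)_{j\ge0}$, with eigenvalues $\lambda_j^0,\lambda_j^1\ge j^\beta/M$.

Put $H_{ij}=\int\nabla e_i^1\cdot H\nabla e_j^0=(\lambda_i^1-\lambda_j^0)\langle e_i^1,e_j^0\rangle_\mu$. Then
$$\langle e_i^1,(P_1-P_0)e_j^0\rangle_\mu=-H_{ij}\int_0^1e^{-t\lambda_i^1-(1-t)\lambda_j^0}\,dt.$$
Splitting at $t=1/2$ bounds the integral by
$$\frac{2e^{-\lambda_j^0/2}}{1+\lambda_i^1}+\frac{2e^{-\lambda_i^1/2}}{1+\lambda_j^0}.$$
By (16) and duality,
$$\sum_i\frac{H_{ij}^2}{(1+\lambda_i^1)^{2}}\le\Gamma^2(1+\lambda_j^0)^k,$$
and the same holds with the two models exchanged. Hence
$$\|P_1-P_0\|_{\rm HS}^2\lesssim\Gamma^2\sum_{l=0,1}\sum_je^{-\lambda_j^l}(1+\lambda_j^l)^k\lesssim\Gamma^2.$$
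Both operators are Hilbert–Schmidt, so $P_1$ also has a density $p_1$. The two chains have the same initial law, so
$$\mathrm{KL}=N\iint p_1\log\frac{p_1}{p_0}\,d\mu\,d\mu\le N\iint\frac{(p_1-p_0)^2}{p_0}\,d\mu\,d\mu\le\frac Nc\|P_1-P_0\|_{\rm HS}^2.\quad∎$$

**The alternatives.** Fix a cube $Q\Subset Q_0$ and a nonzero $\varphi\in C_c^\infty((0,1)^d)$. Define
$$\Psi_1=(\partial_1\varphi)\,I,\qquad \Psi_2=\begin{pmatrix}\partial_2^2\varphi&-\partial_1\partial_2\varphi\\-\partial_1\partial_2\varphi&\partial_1^2\varphi\end{pmatrix}\oplus0_{d-2}.$$
The second profile is the classical Airy stress field, and we use it only when $d\ge2$ and $s>1+d/2$. Both profiles are nonzero, with $\operatorname{div}\Psi_1\ne0$ and $\operatorname{div}\Psi_2=0$.

For $j\in\{1,2\}$ let $1/\rho=\lceil N^{1/(2s+2j+d)}\rceil$. Let $\Psi_{j,\nu}$ be $\Psi_j$ with its argument translated and dilated to the $\nu$th cell of $Q$. For $\omega\in\{0,1\}^{\rho^{-d}}$ put
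$$H_\omega=\varepsilon\rho^s\sum_\nu\omega_\nu\Psi_{j,\nu},\qquad\theta_\omega=(\mu_0,\ A_0+H_\omega/\mu_0).$$
Scaling at integer orders and interpolation give $\|H_\omega\|_{H^s}\lesssim\varepsilon$. The form $\mathcal E$ changes by a factor $1+O(\varepsilon)$. So $\theta_\omega\in\Theta_s$ for small $\varepsilon$. It is isotropic if $j=1$, and it has the same drift as $\theta_0$ if $j=2$.

Each entry of $H_\omega$ is a derivative of order $j$ of a function with $L^2$ norm $O(\varepsilon\rho^{s+j})$. Thus
$$\|H_\omega\|_{H^{-j}(\mathbb R^d)}\lesssim\varepsilon\rho^{s+j}.$$
We now verify (16) for the pair $\theta_0,\theta_\omega$, with $\Gamma\lesssim\varepsilon\rho^{s+j}$. Take $\chi\in C_c^\infty(Q_0)$ equal to one near $\overline Q$. Below, each norm $|\cdot|_t$ may belong to either model.

**Case $j=1$.** Since $H^s$ multiplies $H^1$, Lemma 5 gives
$$\Big|\int\nabla z\cdot H_\omega\nabla f\Big|\lesssim\|H_\omega\|_{H^{-1}}\|\chi z\|_{H^2}\|\chi f\|_{H^{s+1}}\lesssim\varepsilon\rho^{s+1}|z|_2\,|f|_{s+1}.$$

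**Case $j=2$.** In both models $\operatorname{div}S=\operatorname{div}S_0$, which is smooth on $Q_0$. This gives one more derivative of regularity. Indeed, on $Q_0$,
$$\operatorname{div}(S\nabla\partial_lf)=\partial_l(\mu_0Lf)-\partial_lS:\nabla^2f-\partial_l(\operatorname{div}S_0)\cdot\nabla f.$$
Since $s-1>d/2$, the space $H^{s-1}$ is an algebra. By Lemma 5, the right side is locally bounded in $H^{s-1}$ by a multiple of $|f|_{s+2}$. Lemma 4 with $r=s$ then gives $\|\chi f\|_{H^{s+2}}\lesssim|f|_{s+2}$.

Now use $\operatorname{div}H_\omega=0$, and the fact that $H^s$ multiplies $H^2$ because $s>2$:
$$\begin{aligned}\Big|\int\nabla z\cdot H_\omega\nabla f\Big|=\Big|\int z\,H_\omega:\nabla^2f\Big|&\lesssim\|H_\omega\|_{H^{-2}}\|\chi z\|_{H^2}\|\chi f\|_{H^{s+2}}\\&\lesssim\varepsilon\rho^{s+2}|z|_2\,|f|_{s+2}.\end{aligned}$$

**Conclusion.** In both cases Lemma 12 gives
$$\mathrm{KL}(\theta_\omega,\theta_0)\lesssim N\varepsilon^2\rho^{2s+2j}\lesssim\varepsilon^2\rho^{-d}.$$
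By the Varshamov–Gilbert lemma there are at least $2^{\rho^{-d}/8}$ words $\omega$, including $0$, at mutual Hamming distance at least $\rho^{-d}/8$. Their diffusion matrices are separated in $L^2(Q)$ by a multiple of $\varepsilon\rho^s$. If $j=1$, their drifts are separated by a multiple of $\varepsilon\rho^{s-1}$.

For a fixed small $\varepsilon$, the divergences are at most $1/10$ of the logarithm of the number of alternatives. Fano's method [14, Theorem 2.5] then bounds each minimax risk below by a constant times the separation.

The case $j=1$ gives $N^{-s/(2s+2+d)}$ for $A$ and $N^{-(s-1)/(2s+2+d)}$ for $b$, on $\Theta_s^{\rm iso}$ and hence on $\Theta_s$. The case $j=2$ gives $N^{-s/(2s+4+d)}$ for $A$ on $\Theta_s$. ∎

## 6. Proof of Theorem 3

Take $E=U=Q=(0,1)$. Here $A=\sigma^2/2$, $S\propto\exp\int_0^xb/A$ and $\mu=S/A$. These functions are bounded in $H^s(0,1)$ and bounded below, uniformly over the class. So (L) and (G) hold. Put
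$$\ell(x)=x(1-x),\qquad1/\kappa=\lceil N^{1/(2s+4)}\rceil.$$
Then $h\le\kappa$ and $N^{-1/2}\asymp\kappa^{s+2}$.

Define the Hardy-type operator
$$\mathcal Hf(x)=\frac1x\int_0^xf-\frac1{1-x}\int_x^1f=\int_0^1\big[f(\tau x)-f(1-\tau(1-x))\big]\,d\tau.$$
It is bounded on $L^\infty$. Since $\int_0^1\tau^{j-1/2}d\tau<\infty$, it is bounded on $H^j$ for every integer $j\ge0$, and hence on $H^s$. For $f\in D(L)$, the Neumann conditions give
$$Sf'=\int_0^x\mu Lf=\ell\,\mathcal H(\mu Lf).\tag{17}$$

### Upper bound

Take $\phi(x)=-\cos\pi x$ and $g(x)=x^{2m+2}$, and put $u=g(P)\phi$ and $w=\mu Lu$. By (17), for $t\ge0$,
$$\|f\|_{H^{\min(t+2,\,s+1)}}\lesssim\|f\|+\|Lf\|_{H^t}.$$
Also $\|L^ju\|\lesssim1$ for each fixed $j$. Iterating proves (5) on $(0,1)$. By (17), the function
$$v:=u'/\ell=\mathcal Hw/S$$
is bounded in $H^s$.

*Step 1: $v$ is bounded below.* Let $y_t=S\,(e^{tL}\phi)'$ and use the coordinate $z=\int_0^x\mu$. For $t>0$, the function $y$ is a classical solution of $\partial_ty=S\mu\,\partial_z^2y$ that vanishes at $z=0$ and $z=1$. It is continuous up to $t=0$, by (17) and because $\phi\in D(L)$.

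We have $y_0=\pi S\sin\pi x\ge c\sin\pi z$ for a uniform $c>0$. With $\lambda=\pi^2\|S\mu\|_\infty$, the function $ce^{-\lambda t}\sin\pi z$ is a subsolution. The maximum principle at time $2m+2$ gives $v\ge c_1$ for a uniform $c_1>0$.

*Step 2: estimating $v$.* Let $\mathcal U$ consist of the functions $a+\int_0^x\ell\tilde v$ with $|a|\le1$, $\tilde v\ge c_1$ and $\|\tilde v\|_{H^s}\le C_2$. This set is bounded in $H^{s+1}$, and it contains $u$ if $C_2$ is large enough.

Let $\bar\ell$ be the cellwise maximum of $\ell$ at scale $\kappa$. Let $\hat u=\hat a+\int_0^x\ell\hat v$ minimise $\|\bar\ell^{-1}D_\kappa f\|$ over $f\in\mathcal U$, and put $e=\hat u-u$. We have $\sum_{\rm cells}\bar\ell^{-2}\lesssim\sum_{i\ge1}(i\kappa)^{-2}\lesssim\kappa^{-2}$. So (8) and comparison with $u$ give
$$\|\bar\ell^{-1}\pi_\kappa(\mu e)\|\preceq\kappa^{-1}N^{-1/2}\asymp\kappa^{s+1}.\tag{18}$$

Put $\eta=\hat v-v$, so that $e'=\ell\eta$, and let $p=\pi_\kappa^-\eta$. On each cell, let $\tilde p$ be the primitive of $\ell p$ that equals $e$ at the left endpoint. Then $\tilde p\in\mathcal P_\kappa$.

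In the next two displays, norms and integrals are over a single cell. We have
$$\|e-\tilde p\|\le\kappa\bar\ell\,\|\eta-p\|,\qquad\|\tilde p\|^2\lesssim\int\mu\tilde p^2=\int\tilde p\,\pi_\kappa(\mu e)+\int\mu\tilde p\,(\tilde p-e).$$
By concavity, $\ell\ge\bar\ell/4$ on the middle half of the cell. Equivalence of norms on polynomials therefore gives
$$\bar\ell\,\|p\|\lesssim\|\ell p\|=\|\tilde p'\|\lesssim\kappa^{-1}\|\tilde p\|\lesssim\kappa^{-1}\|\pi_\kappa(\mu e)\|+\bar\ell\,\|\eta-p\|.$$
Divide by $\bar\ell$, square, and sum over the cells. By (2) and (18), $\|\hat v-v\|\preceq\kappa^s$.

*Step 3: the coefficients.* With $\hat w$ from Proposition 8,
$$\Big\|\frac{\mathcal H\hat w}{\hat v}-S\Big\|=\Big\|\frac{\mathcal H(\hat w-w)+S(v-\hat v)}{\hat v}\Big\|\preceq h^s+\kappa^s\lesssim\kappa^s.$$
Let $\hat S$ be the $L^2$ projection of $\mathcal H\hat w/\hat v$ onto a closed $H^s$ ball that contains $S$ for every parameter. Then $\|\hat S-S\|\preceq\kappa^s$, and (1) gives $\|\hat S'-S'\|\preceq\kappa^{s-1}$. The upper bounds follow from (15).

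### Lower bound

Let $\theta_0$ be the model with constant $\sigma$ and zero drift, so that $\mu=1$. Its transition density is bounded below. Let $\theta_1$ have $\mu=1$ and $S_1=S_0+H$, where
$$H(x)=\varepsilon\kappa^{s-1/2}\varphi(x/\kappa),\qquad0\ne\varphi\in C_c^\infty(0,1).$$
Since $\|H\|_{H^s}\lesssim\varepsilon$, the model $\theta_1$ is in the class for a fixed small $\varepsilon$.

In either model, (17) gives $\|z'/\ell\|\lesssim|z|_2$ and $\|f'/\ell\|_\infty\lesssim\|Lf\|_\infty\lesssim|f|_3$. Hence (16) holds with
$$\Gamma\lesssim\|\ell^2H\|\lesssim\varepsilon\kappa^{s+2}.$$
By Lemma 12 the divergence stays bounded as $N\to\infty$. In $L^2([0,1])$, the two models are separated by $2\|H\|\asymp\kappa^s$ in $\sigma^2$, and by $\|H'\|\asymp\kappa^{s-1}$ in $b$. The two-point bound [14, Theorem 2.2] completes the proof. ∎

## 7. Verification of the examples

We use three standard facts [2, Chapter 5]. A logarithmic Sobolev inequality implies a Poincaré inequality. It survives multiplication of the density by a factor bounded above and below (Holley–Stroock). It holds for $e^{-V}$ when $\nabla^2V\ge I/C$ (Bakry–Émery). For bounded $J$ we may therefore use the trivial partition, once the logarithmic Sobolev inequality is known.

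**Family 1.** On a bounded Lipschitz domain, the Sobolev and Poincaré inequalities give the logarithmic Sobolev inequality for the uniform law, and hence for $\mu$.

Let $\mathcal C_J$ be the trace on $E$ of a grid of mesh $\asymp J^{-1/d}$. Extend a centred $f$ to $H^1(\mathbb R^d)$ with squared norm $\lesssim\mathcal E(f)$, and apply Poincaré's inequality on each grid cube. This gives (G) with $\beta=2/d$.

**Family 2.** The logarithmic Sobolev inequality follows from the facts above. For compactly supported $f$, integration by parts gives
$$\int f^2\,(x\cdot\nabla V-d)\,e^{-V}=2\int f\,x\cdot\nabla f\,e^{-V}.$$
We have $x\cdot\nabla V\ge|x|^2/C-C|x|$. Cauchy–Schwarz and a cutoff argument then give $\int|x|^2f^2\,d\mu\lesssim\|f\|_\mu^2+\mathcal E(f)$ on the whole form domain. For centred $f$ the right side is $\lesssim\mathcal E(f)$.

Partition $[-r,r]^d$ into cubes of side $\asymp r^{-\alpha}$, and take its complement as one further set. On each small cube $V$ has bounded oscillation, so Poincaré's inequality applies there with constant $O(r^{-2\alpha})$. The complement contributes $O(r^{-2})\,\mathcal E(f)$. There are $O(r^{(1+\alpha)d})$ sets, so (G) holds with $\beta=2/((1+\alpha)d)$.

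**Base points.** Take $A_0=I$. Let $\mu_0$ be uniform in family 1, and proportional to $e^{-|x|^2-|x|^4}$ in family 2. Both semigroups are ultracontractive [7, Chapters 2 and 4]. That is, the transition density $p^{(t)}$ with respect to $\mu_0$ is bounded for every $t>0$.

Choose a compact set $F\subset E$ with $\mu_0(E\setminus F)\sup p^{(1/3)}\le1/2$. Then $\int_Fp^{(1/3)}(x,\cdot)\,d\mu_0\ge1/2$ for all $x$. By interior parabolic regularity and the strong maximum principle, $p^{(1/3)}\ge c>0$ on $F\times F$. Symmetry and the Chapman–Kolmogorov equation give $p^{(1)}\ge c/4$ on $E\times E$.
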